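\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{\bf Quadratic entropy of spherical objects on Calabi-Yau 3-folds via local systems on reducible surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\tT}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Coh}{Coh}
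\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\maketitle

\begin{abstract}
The Bekenstein-Hawking formula predicts that the number of BPS states of mass at most $R$ on a compact Calabi-Yau 3-fold grows like $\exp(cR^2)$. We prove that spherical objects alone have this order of growth. On every projective Calabi-Yau 3-fold, at a fixed Bridgeland stability condition of large volume, the logarithm of the number of semistable spherical objects of mass at most $R$ lies between two positive multiples of $R^2$. This gives a lower bound of the same order for cohomological Donaldson-Thomas invariants. The objects are obtained from local systems on one reducible surface, and their number is bounded below by a Schubert number.
\end{abstract}

\section{Introduction}
Donaldson-Thomas (DT) theory counts semistable objects in the derived category of a Calabi-Yau 3-fold. In string theory these objects describe the BPS states of black holes. The formal structure of the counting invariants is now well understood, but little is known about how many objects there are. In this article we show that every Calabi-Yau 3-fold has as many as the black hole picture requires, up to a constant in the exponent.

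\subsection{Counting invariants and black hole entropy}
Toda~\cite{Tod} applied Joyce's wall-crossing formula to limit stable objects, and proved the rationality of the generating series of Euler characteristics of stable pair moduli spaces. The version with virtual classes was proved by Bridgeland~\cite{BriH}, and the correspondence with Gromov-Witten theory by Pardon~\cite{Par}. These results relate the invariants to one another, and leave their size open.

The size is predicted by physics. The entropy of a four dimensional BPS black hole is homogeneous of degree two in its charge. So for a fixed stability condition and a suitable class $\gamma$, one expects
\begin{align}\label{BH}
\log \#\{\text{BPS states of charge } r\gamma\}\sim \text{const}\cdot r^2 \qquad (r\to\infty).
\end{align}
It matters that the stability condition is fixed. If the large volume limit is taken first, then states with entropy of order $r^3$ are expected to appear; this is the entropy enigma of Denef and Moore~\cite{DM}.

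The count of Strominger and Vafa~\cite{SV} concerns compactifications with extra supersymmetry. The argument of Maldacena, Strominger and Witten~\cite{MSW} applies to a general Calabi-Yau 3-fold. However it treats sheaves on a divisor $P$ with $\lvert\ch_3\rvert\gg P^3$, and the scaling in (\ref{BH}) leaves this range. Growth of the type (\ref{BH}) has been found in models given by cyclic quivers with generic potentials~\cite{DM}, \cite{BBB}. There is also numerical evidence for the five dimensional analogue~\cite{HKMT}, \cite{AKP}. We know of no earlier proof of a lower bound of the order (\ref{BH}) at a fixed stability condition on, say, a quintic 3-fold.

\subsection{Stability conditions of large volume}
Limit stability was introduced as a substitute for Bridgeland stability conditions~\cite{BriS}, which were not known to exist on compact Calabi-Yau 3-folds. They have now been constructed by Chunyi Li~\cite{Li}. For a Calabi-Yau 3-fold $X$ with a very ample divisor $H$, we consider his stability conditions
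$$\sigma_a=(Z_a,\mathcal{P}_a), \qquad a\in\Q,\ a\gg 0,$$
with K\"ahler class $aH$ and zero $B$-field. They are recalled in Section~\ref{sec:stab}.

An object $E\in D^b(X)$ is \textit{spherical} if $\RHom(E,E)\cong\C\oplus\C[-3]$. A stable spherical object is a reduced isolated point of its moduli space, so it counts as exactly one BPS state. For a stability condition $\sigma=(Z,\mathcal P)$, let $\mathfrak n_\sigma(R)$ be the number of $\sigma$-semistable spherical objects with $\lvert Z(E)\rvert\le R$, up to isomorphism and shift.

\subsection{Main result}
\begin{thm}\label{main}
Let $X$ be any Calabi-Yau 3-fold and $H$ a very ample divisor. There are numerical classes $\gamma,\gamma'$ of two dimensional sheaves and constants $c,a_0>0$ with the following property. For every $r\gg0$ there are at least $e^{cr^2}$ pairwise non-isomorphic spherical sheaves of class $r\gamma+\gamma'$, which are Gieseker stable and $\sigma_a$-semistable for all $a\ge a_0$. For each such $r$ and $a$, every neighborhood of $\sigma_a$ contains a stability condition for which all of them are stable.
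\end{thm}

The exponent two is optimal, by Proposition~\ref{upper} below. So we obtain the following.

\begin{cor}\label{cor1}
For each $a\ge a_0$ there are $c_1,c_2>0$ such that
$$e^{c_1R^2}\le \mathfrak n_{\sigma_a}(R)\le e^{c_2R^2}\qquad\text{for all } R\gg0.$$
\end{cor}

The moduli space $M_\sigma(v)$ of $\sigma$-stable objects of class $v$, with any orientation, carries a perverse sheaf of vanishing cycles $\phi$~\cite{BBDJS}. Its hypercohomology is the cohomological DT invariant, which is the mathematical model for the space of BPS states. Each reduced isolated point contributes a direct summand $\C$ to it.

\begin{cor}\label{cor2}
For each $a\ge a_0$ there are stability conditions $\sigma^{(r)}$ converging to $\sigma_a$ such that
$$\dim H^{\ast}(M_{\sigma^{(r)}}(r\gamma+\gamma'),\phi)\ge e^{cr^2}\qquad\text{for all } r\gg0.$$
\end{cor}

In particular, on no Calabi-Yau 3-fold do these dimensions obey a locally uniform exponential bound, of the kind studied for numerical invariants in~\cite{KS}. Our results have two limitations. The constant $c$ is very small, and we do not recover the constant in the Bekenstein-Hawking formula. Also we count states without signs, so we obtain no lower bound for numerical DT invariants. (See Problem~\ref{prob}.)

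\subsection{Idea of the proof}
We first construct a group $\Gamma$ with one relator fewer than generators, which has $2^{n^2}$ irreducible representations of dimension $3n$ deforming only by characters. They come from a Schubert problem, which is transversal by a theorem of Mukhin, Tarasov and Varchenko~\cite{MTV}.

Next we glue line bundles on the components of one reducible surface in $X$, following a two dimensional complex with fundamental group $\Gamma$. This gives a functor $\rho\mapsto E_\rho$ from representations of $\Gamma$ to sheaves. Most components carry the rigid line bundles provided by Voisin's work on Noether-Lefschetz loci~\cite{Voi}, and the remaining two are held in place by incidence conditions. On a Calabi-Yau 3-fold obstructions are dual to deformations, so a redundant condition would produce a tangent vector. For this reason the number of conditions must match the number of parameters at every step. The last deformation, the twist by a character, is removed by an extension with one more rigid line bundle.

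Encoding a group in the dual complex of a reducible surface is an idea of Kapovich and Koll\'ar~\cite{KK}. Our use of incidence conditions is in the spirit of Vakil~\cite{Vak}.

\subsection{Convention}
We work over $\C$. A Calabi-Yau 3-fold is a smooth projective 3-fold $X$ with $K_X\cong\oO_X$ and $H^1(\oO_X)=0$. We write $\kappa=H^3$ and $E(j)=E\otimes\oO_X(jH)$. A line bundle on a surface in $X$ is also regarded as a sheaf on $X$. A sheaf is \textit{acyclic} if all its cohomology groups vanish. ``Very general'' means outside a countable union of proper closed subsets.

\section{Review of stability conditions}\label{sec:stab}
In this section we recall the stability conditions $\sigma_a$, give a stability criterion for two dimensional sheaves, and prove the upper bound in Corollary~\ref{cor1}.

\subsection{Setting}
For $\beta\in\mathbb R$ put $\ch^\beta=e^{-\beta H}\ch$, and let $\Coh^\beta(X)$ be the tilt of $\Coh(X)$ at the value $\beta$ of the slope $\mu=H^2\ch_1/(\kappa\ch_0)$. Tilt stability~\cite{BMT}, \cite{BMS} on $\Coh^\beta(X)$ is defined by
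$$\nu_{\alpha,\beta}=\frac{H\ch_2^\beta-\frac12\alpha^2\kappa\ch_0}{H^2\ch_1^\beta},\qquad \alpha>0.$$
Let $\mathcal N$ be the normal bundle of the embedding $X\subset\mathbb P^d$ by $H$ used in~\cite{CF}.

\begin{thm}\emph{\textbf{\cite{Li}, \cite[Theorem~1.2]{CF}}}
For rational $a\gg0$, put $\alpha^2=a^2/3-H\ch_2(\mathcal N)/(6\kappa)$. There is a stability condition $\sigma_a$ whose heart is the tilt of $\Coh^0(X)$ at $\nu_{\alpha,0}=0$, and whose central charge is
$$Z_a=-\ch_3+\Big(\frac{a^2H^2}{2}-\frac{\ch_2(\mathcal N)}{12}\Big)\ch_1+ia\Big(H\ch_2-\frac{\alpha^2\kappa}{2}\ch_0\Big).$$
\end{thm}

In the notation of~\cite{CF}, this is $\sigma^X_{a,b}$ with $b=-(d+1)/2$. It lies in the distinguished component $\Stab^\dag(X)$ of~\cite{LLL}, where the central charges factor through the Hilbert polynomial.

\begin{thm}\emph{\textbf{\cite[Theorem~1.3]{LLL}}}\label{mass}
For $\sigma=(Z,\mathcal P)\in\Stab^\dag(X)$ and $F\in D^b(X)$, there is a constant $C$ such that $\dim\Hom(F,E)\le C\lvert Z(E)\rvert$ for all $\sigma$-semistable $E$.
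\end{thm}

\subsection{Stability of two dimensional sheaves}
The \textit{slope} of a pure two dimensional sheaf is $H\ch_2/H^2\ch_1$. The bound in the next lemma does not depend on the rank of the sheaf along its support.

\begin{lem}\label{tilt}
Let $E$ be a slope stable two dimensional sheaf of slope zero, with $\Ext^1(\oO_x,E)=0$ for all $x\in X$. Suppose that $E$ is annihilated by a non-zero $f\in H^0(\oO_X(m))$. If $\alpha>m/2$, then $E[1]$ is $\sigma_a$-stable of phase one.
\end{lem}
\begin{proof}
By~\cite[Lemma~2.3]{MP}, it is enough to show that $E$ is $\nu_{\alpha,0}$-stable. This holds for $\alpha\gg0$ by the Bogomolov inequality. If it fails at $\alpha$, then for some $\alpha_1\ge\alpha$ there is an exact sequence $0\to E'\to E\to E''\to0$ of $\nu_{\alpha_1,0}$-semistable objects with $\nu_{\alpha_1,0}=0$. Here $E'$ is a sheaf, and $K=\mathcal H^{-1}(E'')$ is the kernel of $E'\to E$. It is torsion free of the same rank as $E'$, and this rank is positive because $E$ is slope stable.

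The objects $E'$ and $E''$ remain semistable along the wall through $(\alpha_1,0)$, which is the semicircle with center $0$ and radius $\alpha_1$~\cite{Mac}, \cite{BMS}. In particular they lie in $\Coh^\beta(X)$ for $\lvert\beta\rvert<\alpha_1$. Hence $\mu(E'/\mathrm{torsion})\ge\alpha_1$ and $\mu(K)\le-\alpha_1$. But multiplication by $f$ embeds $(E'/\mathrm{torsion})(-m)$ in $K$. So $m\ge2\alpha_1$, a contradiction.
\end{proof}

\subsection{The upper bound}
\begin{prop}\label{upper}
For $\sigma\in\Stab^\dag(X)$, we have $\log\mathfrak n_\sigma(R)=O(R^2)$.
\end{prop}
\begin{proof}
Let $E$ be semistable and spherical, with phase in $(0,1]$ and $\lvert Z(E)\rvert\le R$. Since $\sigma$ is at finite distance from $\sigma_a$, the cohomology sheaves of $E$ lie in a fixed range $[-e,e]$. Choose the first $2e+6$ terms of a resolution of the diagonal of $X\times X$, such that the $j$-th term is a sum of copies of $\oO(-a_j)\boxtimes\oO(-b_j)$ and $b_0<b_1<\cdots$. The corresponding integral functor takes $E$ to an object $P$ with
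$$\mathcal H^{-e-1}(P)=0,\qquad \tau_{\ge-e}P\cong E.$$
This object is an iterated cone of shifts of $\mathbf R\Gamma(E(-a_j))\otimes\oO(-b_j)$. Since $H^{>0}(\oO(b_j-b_i))=0$ for $j>i$, it is represented by a complex of sums of the $\oO(-b_j)$, in a fixed range of degrees. Its total rank is $O(R)$ by Theorem~\ref{mass}.

The number of choices for the terms of such a complex is polynomial in $R$. For each choice, the differentials form a closed subset defined by quadrics in an affine space of dimension $O(R^2)$. By B\'ezout's theorem it has $2^{O(R^2)}$ irreducible components. Near $P$ the complexes remain exact in degree $-e-1$, so their truncations form a flat deformation of $E$. These truncations are isomorphic to $E$ on an open neighborhood of $P$, because $\Ext^1(E,E)=0$. Hence non-isomorphic objects $E$ give different irreducible components.
\end{proof}

\section{A group with many unobstructed representations}\label{sec:group}
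The constructions in this section do not depend on $X$.

\subsection{A Schubert problem}
Let $\mathbb V$ be the space of polynomials in $z$ of degree less than $32n$. Let $\Omega_n$ be the scheme of $2n$-dimensional subspaces $W\subset\mathbb V$ such that, for each $\nu=1,\dots,60$, the polynomials in $W$ which vanish to order $2n$ at $z=\nu$ form a space of dimension at least $n$. It is the intersection of $60$ Schubert varieties for the partition $(n^n)$, in a Grassmannian of dimension $60n^2$. The flags osculate the rational normal curve at distinct real points. Mukhin, Tarasov and Varchenko~\cite{MTV} proved that a zero dimensional intersection for such flags is transversal. Thus $\Omega_n$ is finite and reduced.

\begin{lem}\label{count}
We have $\lvert\Omega_n\rvert\ge2^{n^2}$.
\end{lem}
\begin{proof}
Let $U$ be the irreducible representation of $\GL_{2n}$ with highest weight $(n^n)$. Then $\lvert\Omega_n\rvert$ is the multiplicity of $\det^{30n}$ in $U^{\otimes60}$. Since $U^\vee\otimes\det^n\cong U$, this equals $\sum m_\pi^2$, where $m_\pi$ are the multiplicities of the irreducible representations $\pi$ in $U^{\otimes30}$. The Cauchy formula and the Weyl dimension formula give
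$$\sum_{m_\pi\ne0}(\dim\pi)^2\le\dim\mathrm{Sym}^{30n^2}\C^{4n^2}\le2^{34n^2},\qquad
\dim U=\prod_{i,j=1}^n\frac{n+i+j-1}{i+j-1}\ge\Big(\frac32\Big)^{n^2}.$$
By the Cauchy-Schwarz inequality, $(\dim U)^{60}\le2^{34n^2}\lvert\Omega_n\rvert$. Finally $(3/2)^{60}>2^{35}$.
\end{proof}

The Wronskian of $W\in\Omega_n$ has degree at most $60n^2$, so it is a constant multiple of $\prod(z-\nu)^{n^2}$. Therefore the vanishing orders of $W$ are $0,\dots,2n-1$ at $z=0$, and $0,\dots,n-1,2n,\dots,3n-1$ at $z=\nu$.

We now describe $\Omega_n$ by a system of matrix equations which does not depend on $n$. Write $\mathbb V=V_0\oplus\dots\oplus V_{31}$, where $V_i$ is spanned by $z^{in},\dots,z^{in+n-1}$. The operators $tf(z)=f(z/2)$ and $uf(z)=f(z+1)$ satisfy $tu=u^2t$, and $t$ is block diagonal. For $i\ge1$ the block $u_{0i}\colon V_i\to V_0$ is a matrix of binomial coefficients with determinant one, and we use it to identify $V_i$ with $V_0$. Then all the blocks are elements of $\End V_0$, and $u_{0i}=1$ for $i\ge1$. Put $y=t_{00}$ and $s_i=t_{ii}y^{-1}$, so $s_0=1$.

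By the vanishing orders at $0$, the space $W$ is the image of a unique map $\iota=(1,\omega)\colon V_0\oplus V_1\to\mathbb V$, where $\omega$ has $60$ blocks. Let $(u^\nu\iota)_i$ be the $i$-th block row of $u^\nu\iota$. By the vanishing orders at $\nu$, the row $(u^\nu\iota)_0$ has rank $n$. So there are unique $k_\nu\in\End V_0$ such that
\begin{align}\label{system}
s_i\,yu_{ij}y^{-1}=(u^2)_{ij}s_j\quad(0\le i,j\le31),\qquad (u^\nu\iota)_1=k_\nu(u^\nu\iota)_0\quad(1\le\nu\le60).
\end{align}
Besides $y$, the unknown blocks $s_i,u_{ij},\omega,k_\nu$ number $31+993+60+60=1144$. We rename them $x_1,\dots,x_{1144}$. There are also $1024+120=1144$ block equations, which we write as $f_j=0$. Each $f_j$ is a non-commutative polynomial over $\Z$ in the $x_i$ and the $yx_iy^{-1}$.

\begin{lem}\label{matrix}
Let $(y,x)$ be the solution of (\ref{system}) given by $W\in\Omega_n$.

(i) Every first order deformation of this solution comes from conjugation by $\GL(V_0)$ and rescaling of $y$.

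(ii) The matrices $(y,x)$ act irreducibly on $V_0$, and their class up to conjugation and rescaling of $y$ determines $W$.
\end{lem}
\begin{proof}
(i) The logarithm $e=d/dz$ of $u$ satisfies $tet^{-1}=2e$, and $t$ is diagonal with distinct eigenvalues. After a block diagonal conjugation we may assume $\dot t=\tau t$ with $\tau$ diagonal. The linearized equation is
$$2[\tau,e]+(\mathrm{Ad}\,t-2)\dot e=0.$$
The first term lies in the $2$-eigenspace of $\mathrm{Ad}\,t$ and the second in the sum of the other eigenspaces, so both vanish. Hence $\tau$ is a scalar and $\dot e=[\tau',e]$ with $\tau'$ diagonal. So $(\dot t,\dot u)$ comes from rescaling $t$ and a block diagonal conjugation. The blocks of this conjugation are equal, since $\dot u_{0i}=0$ for $i\ge1$. We may therefore assume $\dot t=\dot u=0$. Then $\dot\omega$ is tangent to $\Omega_n$, so $\dot\omega=0$ and $\dot k_\nu=0$.

(ii) An invariant subspace $V'\subset V_0$ gives a subspace $V'^{\oplus32}\subset\mathbb V$ stable under $t$ and $u$. Such a subspace consists of all polynomials below some degree, so $V'=0$ or $V_0$. The spectrum of $y$ excludes a non-trivial rescaling. A conjugation between two solutions gives an operator on $\mathbb V$ commuting with $t$ and $u$, hence a scalar.
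\end{proof}

\subsection{From matrix equations to a group}
Let $c_1,\dots,c_l$ be generators of $\SL_3(\Z)$, and let $\Phi$ be the free group on the letters $c_1,\dots,c_l,Y,X_1,\dots,X_{1144}$. Let $\deg\colon\Phi\to\Z$ be the exponent sum of $Y$. Each $\lambda\in\C^\ast$ gives a character $\lambda^{\deg}$. Write $e_{ij}$ for the $3\times3$ matrix units, and $E_{ij}(x)=1+e_{ij}\otimes x$. For $W\in\Omega_n$ we define a representation $\rho_W$ of $\Phi$ on $\C^3\otimes V_0$ by
$$c_i\mapsto c_i\otimes1,\qquad Y\mapsto1\otimes y,\qquad X_j\mapsto E_{12}(x_j).$$
By Lemma~\ref{matrix} (ii), it is irreducible and the isomorphism class of $\rho_W\otimes\lambda^{\deg}$ determines $W$.

\begin{prop}\label{group}
There is a quotient $\Gamma_0$ of $\Phi$ by $l+1144$ relators of degree zero, such that for all $n$ and all $W\in\Omega_n$ the representation $\rho_W$ factors through $\Gamma_0$, and the following hold.

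(i) $H^1(\Gamma_0,\End\rho_W)$ and $H^1(\Gamma_0,\C)$ are spanned by the scalar cocycle $\deg$.

(ii) $H^1(\Gamma_0,\rho_W\otimes\lambda^{\deg})=H^1(\Gamma_0,\rho_W^\vee\otimes\lambda^{\deg})=0$ for all $\lambda$, and $H^1(\Gamma_0,\lambda^{\deg})=0$ for $\lambda\ne1$.
\end{prop}
\begin{proof}
Let $\Phi_0$ be the group of words of degree zero which are trivial in every $\rho_W$. It acts trivially on each coefficient module $M$ in the statement. As a representation of $\SL_3(\Z)$, we have $M=\bigoplus U\otimes_\Q M_U$, where $U$ runs over $\Q$, $\Q^3$, $(\Q^3)^\vee$ and $\mathfrak{sl}_3(\Q)$. Let $\xi\colon\Phi\to M$ be a cocycle, with components $\xi_U$. By a \textit{$U$-form} we mean an expression $\sum_i(\ell_i\otimes1)\xi_U(w_i)$ with $\ell_i\in U^\vee$ and $w_i\in\Phi_0$. Forms vanish on coboundaries.

For $w,w'\in\Phi_0$ and a word $c$ in the $c_i$, we have $\xi(ww')=\xi(w)+\xi(w')$ and $\xi(cwc^{-1})=c\,\xi(w)$. Moreover $\Q[\SL_3(\Z)]\to\prod_U\End U$ is surjective, since the four representations are absolutely irreducible and distinct. Clearing denominators, we obtain the following statement.
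\begin{quote}
$(\ast)$ Given $\dim U$ many $U$-forms for each $U$, there is a single word $w\in\Phi_0$ such that, for all $M$ and $\xi$, we have $\xi(w)=0$ if and only if all these forms vanish.
\end{quote}
So it is enough to list $(l+1144)\dim U$ forms for each $U$.

\textit{The first $l$ relators.} We have $H^1(\SL_3(\Z),U)=0$ by~\cite[\S16]{BaMS}. So the relations of $\SL_3(\Z)$ provide $(l-1)\dim U$ forms for $U\ne\Q$, and $l$ forms for $U=\Q$, which force $\xi$ to be a coboundary on the $c_i$. From now on we assume $\xi(c_i)=0$. Then $\xi([c,Y])=(c-1)\xi(Y)$. For $U\ne\Q$ these commutators provide $\dim U$ more forms, which force $\xi_U(Y)=0$.

\textit{One relator for each $X_j$.} The matrices $E_{13}(1)$, $E_{32}(1)$ and $\mathrm{diag}(-1,-1,1)$ commute with $E_{12}(x_j)$. Their common invariants are zero in $\Q^3$ and $(\Q^3)^\vee$, and are spanned by $e_{12}$ in $\mathfrak{sl}_3$. Their commutators with $X_j$ thus provide $3$, $3$ and $7$ forms, which force $\xi_U(X_j)$ to lie in these invariants for $U\neq\Q$. As the $\Q$-form we take $\xi_\Q(cX_jc^{-1}X_j)$ with $c=\mathrm{diag}(-1,1,-1)$. When the previous forms vanish, it equals $2\xi_\Q(X_j)$.

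One $\mathfrak{sl}_3$-form remains for each $j$. Using conjugation by $Y$ and by $\SL_3(\Z)$, and the identities
$$E_{12}(x)E_{12}(x')=E_{12}(x+x'),\qquad[E_{13}(x),E_{32}(x')]=E_{12}(xx'),$$
we find a word $w_j$ of degree zero whose value at arbitrary matrices $(y,x)$ is $E_{12}(f_j(y,x))$. It lies in $\Phi_0$. We take the $e_{12}$-coordinate of $\xi(w_j)$.

Now let $\xi$ be a cocycle of $\Gamma_0$, normalized by $\xi(c_i)=0$. If $M$ is a twist of $\rho_W$ or $\rho_W^\vee$, then $\xi$ vanishes on all the generators. If $M$ is a character, then $\xi$ is determined by $\xi(Y)$, which gives the assertions for characters. If $M=\End\rho_W$, then $\xi(Y)\in1\otimes\End V_0$ and $\xi(X_j)\in e_{12}\otimes\End V_0$. So $\xi$ is a first order deformation of $(y,x)$, and the last forms say that it preserves the equations $f_j=0$. Lemma~\ref{matrix} (i) finishes the proof.
\end{proof}

\subsection{Adding a chain of characters}
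Let $c_0\in\SL_3(\Z)$ be a cyclic permutation matrix, written as a word in the $c_i$, and put $Y'=Yc_0$. We define
$$\Gamma=\langle\,\Gamma_0,Z_3,Z_5\mid Y'Z_qY'^{-1}=Z_q^{\,q}\ \ (q=3,5)\,\rangle,\qquad\deg Z_q=0.$$
This presentation has one relator fewer than generators, and $b_1(\Gamma)=1$. We extend $\rho_W$ to $\Gamma$ by $Z_q\mapsto1$.

\begin{prop}\label{chain}
For $W\in\Omega_n$ and $q_1,\dots,q_s\in\{3,5\}$, put $\mu_j=(q_1\cdots q_j)^{-1}$. There is a representation $\rho$ of $\Gamma$ which has a unique composition series, with factors
$$\rho_W,\ \mu_1^{\deg},\ \dots,\ \mu_s^{\deg}$$
from bottom to top, and which satisfies $h^0(\Gamma,\End\rho)=h^1(\Gamma,\End\rho)=1$.
\end{prop}
\begin{proof}
Let $\Gamma_0$ act on the direct sum of these factors, and let $v_j$ span $\mu_j^{\deg}$. The eigenvalues of $\rho_W(Y')$ are the distinct numbers $\zeta2^{-i}$ with $\zeta^3=1$ and $0\le i<n$. Let $v_0$ be an eigenvector with eigenvalue one. Define $e_qv_j=v_{j-1}$ if $q_j=q$, and let $e_q$ vanish on the other $v_j$ and on $\rho_W$. Then $Z_q\mapsto\exp(e_q)$ defines $\rho$. The factors are pairwise non-isomorphic for $\Gamma_0$, so the assertions about the composition series and $h^0$ follow.

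By Proposition~\ref{group}, a cocycle is cohomologous to one whose restriction to $\Gamma_0$ is $\tau\cdot\deg$, where $\tau$ is a scalar on each factor. The new relations give $q[\tau,e_q]+(\mathrm{Ad}\,Y'-q)\dot e_q=0$. The $q$-eigenspace of $\mathrm{Ad}\,Y'$ is spanned by the maps $v_j\mapsto v_{j-1}$ with $q_j=q$. As in Lemma~\ref{matrix}, it follows that $\tau$ is a scalar, and that $\dot e_q=[\tau',e_q]$ for a single $\tau'$ which is a scalar on each factor. Hence $H^1$ is spanned by $\deg$.
\end{proof}

\subsection{A bipartite model for $\Gamma$}
Let $K_{A,3}$ be the complete bipartite graph with vertices $i\in\{1,\dots,A\}$ on one side and $b\in\{1,2,3\}$ on the other.

\begin{lem}\label{complex}
There is an integer $g\geq1$ with the following property. For each $A\ge3g$, one can attach discs to $K_{A,3}$ along $4$-cycles so that the resulting complex has fundamental group $\Gamma$ and Euler characteristic zero, and the following hold.

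(i) The number of discs through $b$ and $b'$ is $A-g-1$ for $\{b,b'\}=\{1,2\}$ or $\{1,3\}$, and $2g-1$ for $\{2,3\}$. Each $i$ lies on at most six discs.

(ii) The universal covering is given by transports $h_{ib}\in\Gamma$ from $i$ to $b$, each of which is either trivial or of positive degree. We have $h_{ib}=1$ if $b=2$ or $i>3g$, and some $h_{ib}$ has positive degree.
\end{lem}
\begin{proof}
By adding generators together with their definitions, we present $\Gamma$ by a set $\Xi$ of $g$ generators and $g-1$ relations $z=yx$, with $x,y,z\in\Xi\cup\{1\}$. We can also arrange that some $x_\ast\in\Xi$ satisfies $\deg x_\ast>\lvert\deg x\rvert$ for all other $x\in\Xi\cup\{1\}$.

Take three vertices, and for each $x\in\Xi\cup\{1\}$ take three edges $x^{12},x^{23},x^{13}$. Attach a triangle with sides $x^{12},y^{23},z^{13}$ for each relation, and for each triple $(x,y,z)$ of the form $(1,1,1)$, $(x,1,x)$ or $(1,x,x)$. This complex has $3g$ triangles, fundamental group $\Gamma$ and Euler characteristic zero. Add $A-3g$ triangles, each with sides $x_\ast^{12}$, $1^{13}$ and a new edge representing $y=x_\ast^{-1}$. The homotopy type does not change.

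Replace the $i$-th triangle by a tripod with center $i$. If an edge between $b$ and $b'$ lies on the triangles $i_1,\dots,i_m$, replace it by $m-1$ discs attached along the cycles $(i_j,b,i_{j+1},b')$. This is again a homotopy equivalence, and (i) follows by counting edges. For (ii), give the triangle $(x,y,z)$ the transports $(h_{i1},h_{i2},h_{i3})=(x^{-1}x_\ast,1,yx_\ast)$.
\end{proof}

\section{Sheaves on a configuration of surfaces}\label{sec:conf}
From now on $k$ is a fixed even integer, sufficiently large in terms of $X$, $H$ and $g$. All the surfaces below are smooth members of $\lvert kH\rvert$.

\subsection{Line bundles on surfaces}
For such a surface $S$, we have $K_S=\oO_S(k)$ and $H^1(\oO_S)=0$. If $L$ is a line bundle on $S$, then $\Ext^1_X(L,L)$ is the kernel of the obstruction map
$$\mathrm{ob}_L\colon H^0(\oO_S(k))\to H^2(\oO_S).$$
This map is linear in $c_1(L)$ and vanishes for $L=\oO_S(1)$. Its source and target have the same dimension. If $S'$ meets $S$ transversally and $L'$ is a line bundle on $S'$, then
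\begin{align}\label{RHom}
\RHom_X(L,L')=\mathbf R\Gamma(S\cap S',L^{-1}\otimes L'(k))[-1].
\end{align}
The curve $S\cap S'$ is connected, of degree $\kappa k^2$ and genus $\kappa k^3+1$.

\begin{defi}
A pair $(S,L)$ is \textit{rigid} if $L\cdot H=0$ and $\mathrm{ob}_L$ is bijective.
\end{defi}

In this case $L$ is not numerically trivial, and $L^m(j)$ is a spherical sheaf on $X$ for all $m\ne0$ and all $j$.

\begin{thm}\emph{\textbf{\cite{Voi}}}\label{voisin}
The surfaces which belong to a rigid pair are Zariski dense in $\lvert kH\rvert$.
\end{thm}
\begin{proof}
By~\cite[Proposition~2]{Voi}, a general $S$ has a $(1,1)$-class for which the obstruction map is surjective. As in the proof of~\cite[Proposition~1]{Voi}, this class may be taken real, and then the map from the bundle of real $(1,1)$-classes to $H^2(S,\mathbb R)$ is a submersion near it. So the rational $(1,1)$-classes are dense near it. We subtract a multiple of $H$ from such a class and clear denominators.
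\end{proof}

We also need surfaces which move. Let $\mathfrak B$ be the smooth irreducible variety of pairs $(R,T)$, where $R$ is a smooth intersection of two members of $\lvert H\rvert$ and $T\in\lvert kH\rvert$ is a smooth surface containing $R$. Its dimension $D$ is asymptotic to $\kappa k^3/6$. The line bundle $L_R=\oO_T(kR-H)$ satisfies $L_R\cdot H=0$ and $L_R\cdot R<0$.

\begin{lem}\label{moving}
For $m\neq0$ and all $j$, the subspace $\Ext^1_X(L_R^m(j),L_R^m(j))\subset H^0(\oO_T(k))$ is the tangent space of $\mathfrak B$.
\end{lem}
\begin{proof}
Up to a non-zero scalar, the obstruction map is the composition
$$H^0(\oO_T(k))\to H^0(\oO_R(k))\to H^1(N_{R/T})\to H^2(\oO_T).$$
The first map is surjective, and the last one is its dual, hence injective. So the kernel consists of the first order deformations of $T$ along which $R$ deforms. The deformation of $R$ is unique, since $R^2<0$. It is again a complete intersection, since $H^0(\oO_X(1))\to H^0(\oO_R(1))$ is surjective.
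\end{proof}

The next lemma will make the powers of a line bundle behave like general line bundles on curves.

\begin{lem}\label{dense}
Let $S$ be a smooth projective surface with $b_1(S)=0$, and $\Lambda$ a very ample linear system of curves of positive genus. Let $L$ be a line bundle of degree zero on these curves which is not numerically trivial. Let $\ell$ be a point of an abelian variety $J$. For very general $C\in\Lambda$, the Zariski closure of the group generated by $(L|_C,\ell)\in\Pic^0(C)\times J$ contains $\Pic^0(C)\times\{0\}$.
\end{lem}
\begin{proof}
It suffices to treat the geometric generic member $C$ of a Lefschetz pencil. The vanishing cycles are conjugate up to sign and span $H_1(C,\Q)$. In particular they are non-zero, so all members of the pencil are irreducible. If a power of $L$ were trivial on $C$, its pull-back to the total space of the pencil would be a multiple of the fiber. This multiple would be zero, as one sees on an exceptional curve. Hence $L|_C$ is not torsion.

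The identity component $B$ of the closure is defined over the function field of the pencil. So $H_1(B,\Q)$ is invariant under monodromy, and its projection to $H_1(C,\Q)$ is non-zero. By the Picard-Lefschetz formula it contains one vanishing cycle, and hence all of them.
\end{proof}

We shall also apply the lemma to the curves cut on a surface by the members of $\lvert kH\rvert$ through at most nine points, or through a curve $R$ as above which is transversal to the surface. These systems become very ample after blowing up their base points.

\subsection{Configurations}
Choose $\epsilon_3\in\{1,2\}$ so that $A=D-g+2-\epsilon_3$ is odd, and put
$$\epsilon_2=2g-1+\epsilon_3,\qquad\delta=(A+3)\kappa k^2.$$
We define a finite set $P$. Each $p\in P$ comes with subsets $A_p\subset\{1,\dots,A\}$ and $B_p\subset\{1,2,3\}$, and its \textit{type} is $(\lvert A_p\rvert,\lvert B_p\rvert)$. We write $P_{ib}=\{p: i\in A_p,\ b\in B_p\}$.
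\begin{itemize}
\item Take one element of type $(2,2)$ for each disc in Lemma~\ref{complex}.
\item For $b=2,3$, take $\epsilon_b$ elements of type $(3,1)$ with $B_p=\{b\}$, all with disjoint sets $A_p$.
\end{itemize}
We call these elements \textit{special}, and say that a special element \textit{pins} $b$ if $b=\max B_p$. Each of $b=2,3$ is pinned by exactly $D$ elements, and each $i$ belongs to at most seven special elements.
\begin{itemize}
\item At this stage $\sum_i(\delta+1-\lvert P_{ib}\rvert)$ is odd for exactly two values of $b$, since $A(\delta+1)$ and $\epsilon_2+\epsilon_3$ are odd. Take one element of type $(1,2)$ with these two values.
\item Add elements of type $(2,1)$ until $\lvert P_{ib}\rvert=\delta+1$ for all $i$ and $b$.
\end{itemize}
For the last step, first take $\kappa k^2$ elements for each triple $(i,i',b)$. For each $b$, the remaining deficits lie between $4\kappa k^2-7$ and $4\kappa k^2+1$ and have even sum, so they are the degrees of a multigraph without loops. In this way at most $5\kappa k^2+1$ elements of type $(2,1)$ are used for each triple.

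Let $\Delta$ be the complex obtained from $K_{A,3}$ by attaching, for each $p$, a cone with apex $p$ over the complete bipartite graph on $A_p$ and $B_p$. This graph is a tree unless $p$ has type $(2,2)$. So $\Delta$ is homotopy equivalent to the complex of Lemma~\ref{complex}. Since $b_1(\Gamma)=1$, we have
\begin{align}\label{Delta}
\pi_1(\Delta)=\Gamma,\qquad\chi(\Delta)=0,\qquad H_2(\Delta,\Z)=0.
\end{align}
We extend the transports to $\Delta$ by choosing $h_{ip},h_{pb}\in\Gamma$ with $h_{pb}h_{ip}=h_{ib}$.

Fix two surfaces $S_0$ and $T_1$ which belong to rigid pairs and meet transversally. A \textit{configuration} is obtained by choosing successively
\begin{itemize}
\item pairs $(R_2,T_2),(R_3,T_3)\in\mathfrak B$,
\item a point $p\in\bigcap_{b\in B_p}T_b$ for each special element $p$,
\item surfaces $S_1,\dots,S_A$, with $S_i$ passing through the special points $p$ such that $i\in A_p$.
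\end{itemize}
We only consider general choices. By Bertini's theorem, any two or three of the $A+4$ surfaces meet transversally. The only points on more than three surfaces are the special points, and each lies on exactly the four prescribed ones. We label all the triple points, and realize the non-special elements of $P$ as distinct triple points on the prescribed surfaces. This is possible because three surfaces meet in $\kappa k^3$ points. Taking a connected component of the resulting finite \'etale cover, we obtain a smooth irreducible variety $\cC$ of configurations.

Let $\tT_b\subset H^0(\oO_{T_b}(k))$ be the tangent space of $\mathfrak B$, for $b=2,3$. Choose the points which pin $b$ one at a time, with those of type $(3,1)$ last. The sections vanishing on a curve $T_b\cap T_{b'}$ form a line, and $\epsilon_b\ge1$. So each point imposes a new condition on $\tT_b$. After shrinking $\cC$, evaluation at these $D$ points is therefore an isomorphism $\tT_b\cong\C^D$.

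Consider the map which linearizes the incidence conditions,
\begin{align}\label{position}
\Pi\colon\bigoplus_{p\in P}T_pX\oplus\tT_2\oplus\tT_3\longrightarrow\bigoplus_{p\in S}\oO(k)|_p,\qquad(x,z)\longmapsto\big(ds(x_p)+z_S(p)\big).
\end{align}
Here $S=\{s=0\}$ runs over the surfaces of the configuration through $p$, and $z_S=0$ unless $S=T_2$ or $T_3$.

\begin{lem}\label{etale}
The map $\Pi$ is block triangular with invertible diagonal blocks. The map $\cC\to\lvert kH\rvert^A$ given by $(S_1,\dots,S_A)$ is \'etale.
\end{lem}
\begin{proof}
Order the unknowns as follows: the $x_p$ for $p$ pinning $2$, then $z_{T_2}$, the $x_p$ for $p$ pinning $3$, then $z_{T_3}$, and finally the other $x_p$. Each $x_p$ is determined by the three surfaces through $p$ which it does not pin. Each $z_{T_b}$ is determined by its values at the points which pin $b$. This proves the first assertion, and shows that the map from $\cC$ is unramified. Since there are $2D$ special points, each on four surfaces, we have $\dim\cC=A\dim\lvert kH\rvert$.
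\end{proof}

\subsection{The sheaves $E_\rho$}
Take a configuration, and line bundles $L_i$ on $S_i$ $(0\le i\le A)$ and $L'_b$ on $T_b$, all of degree zero with respect to $H$. We put
$$F_i=L_i(k/2+3)\quad(i\ge1),\qquad G_b=L'_b(k/2-A),\qquad N=L_0(k/2).$$
Their slopes are $3$, $-A$ and $0$. On the curve $C_{ib}=S_i\cap T_b$, the line bundle $\lL_{ib}=F_i^{-1}\otimes G_b(k)$ has Euler characteristic $-\delta$. We impose four conditions, and show in the next subsection that they can be satisfied. The first two are as follows.
\begin{itemize}
\item[(C1)] $\RHom(F_i,F_{i'})=0$ for $i\ne i'$, and $\RHom(G_b,G_{b'})=0$ for $b\ne b'$.
\item[(C2)] $\lL_{ib}(P_{ib}-q)$ is acyclic for every point $q\in P_{ib}\cup(C_{ib}\cap S_0)$.
\end{itemize}
By (\ref{RHom}) and (C2), we have $\Ext^1(F_i,G_b)=0$ and $\dim\Ext^2(F_i,G_b)=\delta$. Let $F_i'$ be the kernel of $F_i\to F_i|_P$. A local computation gives $\mathcal{E}xt^1(F_i',G_b)=\lL_{ib}(P_{ib})$. So we have an exact sequence
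\begin{align}\label{residue}
0\to H^0(\lL_{ib}(P_{ib}))\to\bigoplus_{p\in P_{ib}}\Ext^2(F_i|_p,G_b)\to\Ext^2(F_i,G_b)\to0,
\end{align}
in which the first map takes polar parts. By (C2), the first space is spanned by a section $\tau_{ib}$ which has a pole at each point of $P_{ib}$ and no zero on $S_0$.

After trivializing the lines $\Hom(F_i,\oO_p)$ and $\Ext^2(\oO_p,G_b)$, the polar parts form a $\C^\ast$-valued $2$-cochain on the triangles $(i,p,b)$ of $\Delta$. By (\ref{Delta}) it is a coboundary. So we can rescale the $\tau_{ib}$, and choose generators $I_{ip}\in\Hom(F_i,\oO_p)$ and $J_{pb}\in\Ext^2(\oO_p,G_b)$, such that the polar part of $\tau_{ib}$ at $p$ is $J_{pb}I_{ip}$. We call this choice a \textit{normalization}. By (\ref{residue}), the space $\Ext^2(F_i,G_b)$ is spanned by the classes $J_{pb}I_{ip}$, with the single relation
\begin{align}\label{relation}
\sum_{p\in P_{ib}}J_{pb}I_{ip}=0.
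\end{align}

Put $F=\bigoplus F_i$ and $G=\bigoplus G_b$. For a representation $\rho$ of $\Gamma$ on $V$, we define
$$I=(I_{ip}\otimes\rho(h_{ip}))\colon F\otimes V\to\oO_P\otimes V,\qquad J=(J_{pb}\otimes\rho(h_{pb}))\colon\oO_P\otimes V\to G\otimes V[2].$$
Then $I$ is surjective, and $JI=0$ by (\ref{relation}). Since $\Ext^1(F,G)=0$, the class $J$ comes from a unique extension
\begin{align}\label{Erho}
0\to G\otimes V\to E_\rho\to\ker I\to0.
\end{align}
Since $\Hom(\ker I,G)=0$, this defines an exact faithful functor $\rho\mapsto E_\rho$. Along $C_{ib}\setminus P$ the extension class is $\tau_{ib}\otimes\rho(h_{ib})$. The sheaf $E_\rho$ is pure of slope zero, and its class is $(\dim\rho)\gamma$, where
$$\gamma=[F]+[G]-[\oO_P].$$
We also put $\gamma'=[N]$.

Next we compute $\RHom(N,E_\rho)$. On the curves $Z_i=S_0\cap S_i$ and $Z'_b=S_0\cap T_b$, consider the line bundles
$$Q_i=N^{-1}\otimes F_i(k),\qquad Q'_b=N^{-1}\otimes G_b(k).$$
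Their Euler characteristics are $3\kappa k^2$ and $-A\kappa k^2$.
\begin{itemize}
\item[(C3)] $H^1(Q_i)=0$ and $H^0(Q'_b)=0$ for all $i$ and $b$.
\end{itemize}
Under (C3), restricting (\ref{Erho}) to $S_0$ shows that $\RHom(N,E_\rho)$ is the complex
$$\partial_\rho\colon\bigoplus_iH^0(Q_i)\otimes V\longrightarrow\bigoplus_bH^1(Q'_b)\otimes V,$$
placed in degrees $1$ and $2$. This is a square matrix with blocks $\partial_{ib}\otimes\rho(h_{ib})$. Here $\partial_{ib}$ is a sum over the points $q\in Z_i\cap Z'_b$. The term at $q$ evaluates a section at $q$, multiplies by $\tau_{ib}(q)$, and applies the coboundary $Q'_b(q)|_q\to H^1(Q'_b)$. We define polynomials
$$\theta_\rho(\lambda)=\det\partial_{\rho\otimes\lambda^{\deg}},\qquad\theta=\theta_{\mathrm{triv}}.$$

We call the points of the sets $Z_i\cap Z'_b$ \textit{nodes}. A set $\Sigma$ of nodes is \textit{balanced} if it has $3\kappa k^2$ points on each $Z_i$ and $A\kappa k^2$ points on each $Z'_b$. Its weight is $w(\Sigma)=\sum_{i,b}\lvert\Sigma\cap Z_i\cap Z'_b\rvert\deg h_{ib}$. The Cauchy-Binet formula gives
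\begin{align}\label{CB}
\theta(\lambda)=\sum_{\Sigma\text{ balanced}}c_\Sigma\,\lambda^{w(\Sigma)}\prod_{q\in\Sigma}\tau(q),
\end{align}
where $c_\Sigma\ne0$ if and only if all the line bundles $Q_i(-\Sigma\cap Z_i)$ and $Q'_b(\Sigma\cap Z'_b)$ are acyclic. This is the usual expansion of the theta function of a nodal curve; compare~\cite{Bea}.

By Lemma~\ref{complex} (ii), the weights are non-negative. Weight zero occurs: for $i\le3g$ choose all the points of $\Sigma\cap Z_i$ on $Z'_2$, which is possible since $A\ge9g$. A positive weight also occurs: choose $\kappa k^2$ points in each $Z_i\cap Z'_b$. Let $w_{\max}>0$ be the largest weight.
\begin{itemize}
\item[(C4)] For some normalization, $\theta$ has $w_{\max}$ distinct non-zero roots.
\end{itemize}
We always use such a normalization. Since every $h_{ib}$ of degree zero is trivial, (C4) implies
\begin{align}\label{nonzero}
\theta_\rho(0)=\theta(0)^{\dim\rho}\ne0\qquad\text{for every }\rho.
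\end{align}

\subsection{Choice of the line bundles}
\begin{prop}\label{exist}
There are a configuration and line bundles satisfying (C1)--(C4), such that the sheaves $F_i$, $G_1$ and $N$ are spherical, $\Ext^1(G_b,G_b)=\tT_b$ for $b=2,3$, and
\begin{align}\label{ch3}
\frac{\ch_3(\gamma)}{H^2\ch_1(\gamma)}<\frac{\ch_3(\gamma')}{H^2\ch_1(\gamma')}.
\end{align}
\end{prop}
\begin{proof}
For an element $x$ of a commutative algebraic group, let $\langle x\rangle^0$ be the identity component of the Zariski closure of the group generated by $x$. Every non-empty open subset of $\langle x\rangle^0$ contains $x^m$ for infinitely many $m>0$. In Steps 1 and 2 we take a very general configuration, and put $L_i=\oO_{S_i}$ for $i\ge1$.

\medskip
\textit{Step 1. The line bundles $L'_b$.}
Start with $L_{R_3}$ on $T_3$, with $L_{R_2}$ on $T_2$, and with the rigid line bundle on $T_1$. We choose $L'_b$ as a positive power of these, in the order $b=3,2,1$. Condition (C2) for $b$, and condition (C1) for the pairs $(b,b')$ with $b'>b$, say that the restrictions of $L'_b$ to the curves $C_{ib}$ and $T_b\cap T_{b'}$ avoid finitely many translates of theta divisors. Let $x$ be the class of the starting line bundle in the product of the Jacobians of these curves. By Lemma~\ref{dense}, $\langle x\rangle^0$ surjects onto each factor. So a suitable power exists, and Lemma~\ref{moving} computes $\Ext^1(G_b,G_b)$ for $b=2,3$.

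\medskip
\textit{Step 2. The line bundle $L_0$.}
Let $(S_0,L)$ be a rigid pair. We look for $L_0$ among the positive powers of $L$.

First, the line bundles $Q'_b(\Sigma\cap Z'_b)$ are acyclic for every such power and every balanced $\Sigma$. Indeed, once $T_2$, $T_3$ and the special points are fixed, the surfaces $S_i$ move independently. Each cuts on $Z'_b$ a very ample system of dimension greater than $3\kappa k^2$. By the uniform position principle, the $A\kappa k^2$ points of $\Sigma\cap Z'_b$ are general points of $Z'_b$, and their number exceeds the genus. This applies to all the countably many powers at once, including those chosen in Step 1.

Let $Z$ be the nodal curve obtained from the disjoint union of the $Z_i$ and $Z'_b$ by gluing at the nodes. We have an exact sequence
$$1\to\mathbb T_0\to\Pic^0(Z)\to\prod_i\Pic^0(Z_i)\times\prod_b\Pic^0(Z'_b)\to0,$$
where the torus $\mathbb T_0$ rescales the gluings. Put $\mathbb G=\langle L|_Z\rangle^0$. By Lemma~\ref{dense}, applied to each $Z_i$ in turn, the image of $\mathbb G$ contains $\prod_i\Pic^0(Z_i)$. Let $\mathbb T$ be the torus of tuples $(\zeta_q)$, indexed by the nodes, whose product over each set $Z_i\cap Z'_b$ is one. We claim that $\mathbb G$ contains the image of $\mathbb T\to\mathbb T_0$.

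Let $\eta$ be a character of $\mathbb T_0$ which is trivial on $\mathbb G\cap\mathbb T_0$. It is given by a $1$-cycle $(\eta_q)$ on the dual graph of $Z$. The push-out of the above sequence by $\eta$ splits over the image of $\mathbb G$. Its restriction to $\Pic^0(Z_i)$ is classified by the divisor $\sum_{q\in Z_i}\eta_qq$, so this divisor is principal. As the configuration is very general, the same holds everywhere on $\cC$. Moving $S_i$ around a simple tangency with $Z'_b$, we can exchange any two nodes $q,q'\in Z_i\cap Z'_b$ and fix the other nodes. Hence $(\eta_q-\eta_{q'})(q-q')$ is principal. But $q-q'$ is not torsion, by Lemma~\ref{dense} applied to the blow-up of $S_0$ at $q,q'$ and the difference of the exceptional curves. So $\eta$ is constant on each $Z_i\cap Z'_b$, hence trivial on $\mathbb T$. This proves the claim.

Conditions (C3) and (C4) depend only on $L_0|_Z$, and are open on $\Pic^0(Z)$. By what we have shown, a general $\xi\in\mathbb G$ makes all the $Q_i(-\Sigma\cap Z_i)$ and $Q'_b(\Sigma\cap Z'_b)$ acyclic. In particular it satisfies (C3). On the orbit $\mathbb T\xi\subset\mathbb G$, formula (\ref{CB}) becomes a Laurent polynomial on $\mathbb T\times\C^\ast$,
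$$\sum_\Sigma c'_\Sigma\,\zeta^\Sigma\lambda^{w(\Sigma)},\qquad c'_\Sigma\ne0.$$
For $\Sigma\ne\Sigma'$, the difference of the exponents has entries $0$ and $\pm1$. It has a zero entry in each $Z_i\cap Z'_b$, since $\kappa k^3>6\kappa k^2$. So it is a non-zero primitive character of $\mathbb T$. Hence no terms cancel, and every edge of the Newton polytope has lattice length one. A repeated factor would produce a longer edge, so the Laurent polynomial is square free. Therefore (C4) holds for general $\zeta$, and (C3) and (C4) hold for some positive power $L_0$ of $L$.

\medskip
\textit{Step 3. The line bundles $L_i$.}
The conditions obtained so far hold on a non-empty open subset of $\cC$. We now choose rigid pairs $(S_1,L_1),\dots,(S_A,L_A)$ in turn, and keep the following property. After $i$ choices, there is a non-empty open set $\mathcal U_i$ in the fiber of $\cC$ over $(S_1,\dots,S_i)$ on which, with $L_j=\oO_{S_j}$ for $j>i$, all the conditions hold except (C1) for the pairs $F_j,F_{j'}$ with $j,j'>i$.

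Suppose that $\mathcal U_{i-1}$ is given. By Lemma~\ref{etale}, its image in the product of the remaining copies of $\lvert kH\rvert$ is open. By Theorem~\ref{voisin}, it contains a configuration in which $S_i$ belongs to a rigid pair $(S_i,L)$, and $S_{i+1},\dots,S_A$ are very general in $\lvert kH\rvert$. Let $C$ be the intersection of $S_i$ with the union of all the other surfaces.

All the conditions depend on $L_i$ only through $L_i|_C$, and they are open on $\Pic^0(C)$. For (C4), note that the normalizations form a torsor under a fixed algebraic group over the locus where (C2) holds. The conditions already imposed hold at the identity, hence on a non-empty open subset of $\langle L|_C\rangle^0$. The new conditions $\RHom(F_i,F_j)=0$ for $j>i$ also hold on such a subset, because $\langle L|_C\rangle^0$ surjects onto $\Pic^0(S_i\cap S_j)$ by Lemma~\ref{dense}. So we may take $L_i=L^m$ for infinitely many $m$, and $\mathcal U_i$ exists by openness.

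Finally, $L\cdot L<0$ by the Hodge index theorem. So at the last choice $\ch_3(F_A)\to-\infty$ as $m\to\infty$, and a large $m$ gives (\ref{ch3}).
\end{proof}

\section{Counting spherical sheaves}\label{sec:main}
We fix data as in Proposition~\ref{exist}. They do not depend on the representations considered below.

\subsection{Deformations of $E_\rho$}
\begin{prop}\label{ext}
For representations $\rho,\rho'$ of $\Gamma$, we have $\Hom(E_\rho,E_{\rho'})=\Hom_\Gamma(\rho,\rho')$. If $h^0(\Gamma,\End\rho)=h^1(\Gamma,\End\rho)=1$, then $\dim\Ext^1(E_\rho,E_\rho)\le1$.
\end{prop}
\begin{proof}
In $D^b(X)$, the sheaf $E_\rho$ has a filtration with graded pieces
$$Y_0=F\otimes V,\qquad Y_1=\oO_P\otimes V[-1],\qquad Y_2=G\otimes V,$$
and connecting maps $I$ and $J$. Let $Y'_j$ be the pieces for $\rho'$. There is a spectral sequence converging to $\Ext^\ast(E_\rho,E_{\rho'})$, whose first page consists of the spaces
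$$H^m_w=\bigoplus_j\Ext^m(Y_j,Y'_{j+w}).$$
Its differential $H^m_w\to H^{m+1}_{w+1}$ is the graded commutator with $I+J$. We have $H^0_w=0$ for $w\ne0$, and $H^1_2=0$.

By (\ref{relation}), the row $H^0_0\to H^1_1\to H^2_2$ is
\begin{align}\label{row}
\bigoplus_{\text{vertices of }\Delta}M\longrightarrow\bigoplus_{\text{edges }(i,p),\,(p,b)}M\longrightarrow\bigoplus_{i,b}M^{P_{ib}}/M,
\end{align}
where $M=\Hom(\rho,\rho')$, embedded diagonally in the last term. This is the cochain complex of $\Delta$ with coefficients in $M$, modulo the acyclic subcomplex generated by the cochains on the edges $(i,b)$. So it computes $H^\ast(\Delta,M)$. This bounds $\Hom(E_\rho,E_{\rho'})$ by $\Hom_\Gamma(\rho,\rho')$, and equality holds since the functor is faithful.

Now let $\rho'=\rho$. By (C1) and Proposition~\ref{exist}, the space $H^1_0$ is the source of (\ref{position}) tensored with $\End V$, and $H^2_1$ is the target tensored with $\End V$. Resolving a line bundle on $S=\{s=0\}$ locally by $s$, we see that the product of a generator $I_{ip}$ or $J_{pb}$ with $x\in\Ext^1(\oO_p,\oO_p)=T_pX$ is given by $ds(x)$. Likewise the product of $J_{pb}$ with $z\in\tT_b$ is given by $z(p)$. So $H^1_0\to H^2_1$ is the map $\Pi$, with its entries multiplied by signs and invertible transports. It has the same triangular form as in Lemma~\ref{etale}, and is bijective.

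By Serre duality, $H^1_{-1}\to H^2_0$ is the transpose of this map, so it is also bijective. Similarly $H^1_{-2}\to H^2_{-1}$ is the transpose of the last map in (\ref{row}). We conclude that
$$\dim\Ext^1(E_\rho,E_\rho)\le h^1(\Delta,\End\rho)+h^2(\Delta,\End\rho).$$
By (\ref{Delta}), the hypothesis gives $h^1=1$ and $h^2=0$.
\end{proof}

\subsection{Stability of $E_\rho$}
Choose $a_0$ so that $\sigma_a$ is defined and $\alpha>(A+3)k/2$ for all $a\ge a_0$.

\begin{prop}\label{stable}
If $\rho$ is irreducible, then $E_\rho$ is slope stable and $\Ext^1(\oO_x,E_\rho)=0$ for all $x\in X$. For $a\ge a_0$, the objects $E_\rho[1]$ and $N[1]$ are $\sigma_a$-stable of phase one.
\end{prop}
\begin{proof}
The vanishing is clear for $x\notin P$. For $p\in P$, the connecting map from $\Ext^1(\oO_p,\ker I)=V$ to $\Ext^2(\oO_p,G\otimes V)$ is $J$, which is injective.

Let $E'\subset E_\rho$ be a subsheaf. Its generic fibers define saturated subsheaves $W_i\subset V\otimes\oO_{S_i}$ and $W'_b\subset V\otimes\oO_{T_b}$, of ranks $r_i$ and $r'_b$. Their degrees are non-positive, and vanish only if they are constant. At the generic point of $C_{ib}$, the sheaf $E_\rho$ is free over $\oO_{S_i\cup T_b}$. Multiplying a section of $E'$ by the equation of $S_i$, we see that $\rho(h_{ib})$ carries its value along $C_{ib}$ into $W'_b$. Let $\ell_{ib}$ be the generic rank along $C_{ib}$ of the map $W_i\to V/W'_b$ induced by $\rho(h_{ib})$. Then
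$$H\ch_2(E')\le\sum_i\deg W_i+\sum_b\deg W'_b+\sum_{i,b}\big(\kappa k(r_i-r'_b)-\kappa k^2\ell_{ib}\big).$$
Since $\ell_{ib}\ge\max(0,r_i-r'_b)$, every term is non-positive. If all the terms vanish, then the $W_i$ and $W'_b$ are constant subspaces of the same dimension, matched by the transports. They form a subrepresentation, so they are zero or everything. Hence $E_\rho$ is slope stable. It is annihilated by the product of the equations of the $S_i$ $(i\ge1)$ and $T_b$, so the last assertion follows from Lemma~\ref{tilt}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\begin{proof}
The matrix $\partial_{\rho_W\otimes\lambda^{\deg}}$ has size $O(n)$, and its entries have bounded degree in $\lambda$. So there is an integer $w>0$ with $\deg\theta_{\rho_W}\le wn$ for all $n$ and $W\in\Omega_n$. Given $r\gg0$, we put
$$n=\lfloor r/(w+3)\rfloor,\qquad s=r-3n\ge wn.$$
We construct one sheaf for each $W\in\Omega_n$.

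\medskip
\textit{Step 1. Construction.}
Let $\lambda_0$ be a root of $\theta$ of largest absolute value. By (\ref{nonzero}), the polynomial $\theta_{\rho_W}$ is non-zero. So one of the $s+1$ distinct numbers $\lambda_03^j5^{s-j}$ is not a root of it. Write this number as $\lambda_1=\lambda_0q_1\cdots q_s$, and let $\rho$ be the representation of Proposition~\ref{chain} for $W$ and $q_1,\dots,q_s$. Then
$$\theta_\rho(\lambda)=\theta_{\rho_W}(\lambda)\prod_{j=1}^s\theta(\lambda\mu_j).$$
We have $\lambda_1\mu_s=\lambda_0$, and $\lvert\lambda_1\mu_j\rvert>\lvert\lambda_0\rvert$ for $j<s$. So $\lambda_1$ is a simple root of $\theta_\rho$, and only the last factor vanishes there.

Put $E=E_{\rho\otimes\lambda_1^{\deg}}$. Since the root is simple, $\Ext^1(N,E)$ and $\Ext^2(N,E)$ are one dimensional, and the derivative of $\partial$ in $\lambda$ induces an isomorphism between them. This isomorphism is composition with the class $\varepsilon\in\Ext^1(E,E)$ of the deformation given by varying $\lambda$. By Proposition~\ref{ext}, we have $\Hom(E,E)=\C$ and $\Ext^1(E,E)=\C\varepsilon$. A generator $\eta\in\Ext^1(N,E)$ defines an extension
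$$0\to E\to\eE_W\to N\to0$$
of class $r\gamma+\gamma'$.

\medskip
\textit{Step 2. The sheaf $\eE_W$ is spherical.}
There are no non-zero maps between $E$ and $N$, so $\Hom(\eE_W,\eE_W)=\C$. In the spectral sequence for $\Ext^\ast(\eE_W,\eE_W)$, the non-zero terms of degree one are the lines $\Ext^1(N,E)$, $\Ext^1(E,E)$ and $\Ext^1(E,N)$. The first is the image of $\Hom(E,E)$. The second injects into $\Ext^2(N,E)$, because $\varepsilon\circ\eta\ne0$. The third injects into $\Ext^2(E,E)$, because this map is the Serre dual of the previous one. Hence $\Ext^1(\eE_W,\eE_W)=0$.

\medskip
\textit{Step 3. Stability.}
The sheaf $\eE_W$ is an iterated extension of $N$ and the sheaves $E_\pi$, where $\pi$ runs over the composition factors of $\rho\otimes\lambda_1^{\deg}$. By Proposition~\ref{stable}, it is $\sigma_a$-semistable for $a\ge a_0$, and these are its Jordan-H\"older factors. We claim that
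\begin{align}\label{top}
\Hom(\eE_W,E_\pi)=0\ \text{ for all such }\pi,\qquad\Hom(\eE_W,N)=\C.
\end{align}
By Propositions~\ref{chain} and~\ref{ext}, $\Hom(E,E_\pi)$ is non-zero only for the top factor $\pi$, and then it is spanned by the projection. The image of $\eta$ in $\Ext^1(N,E_\pi)$ is non-zero, because $\RHom(N,-)$ vanishes on the other factors. So the projection does not extend to $\eE_W$, and (\ref{top}) follows.

By (\ref{top}), every proper subobject of $\eE_W[1]$ in $\mathcal P_a(1)$ lies in $E[1]$, so its class is proportional to $\gamma$. By the support property, these are the only subobjects which can destabilize $\eE_W[1]$ in a small neighborhood of $\sigma_a$~\cite[\S9]{BriK}. The Hilbert polynomials of $\gamma$ and $\gamma'$ are linearly independent by (\ref{ch3}). So there are stability conditions arbitrarily close to $\sigma_a$ for which the phase of $E$ is smaller than that of $N$. All the finitely many sheaves $\eE_W$ are stable for those which are close enough.

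For Gieseker stability, let $E'\subset\eE_W$ be a proper saturated subsheaf of slope zero. Then $\eE_W/E'$ has a slope stable quotient $Q$ of slope zero. One of the sheaves $N$, $E_\pi$ maps non-trivially to $Q$, and this map is injective with zero dimensional cokernel. It is an isomorphism, since $Q$ is pure and $\Ext^1(\oO_x,-)$ vanishes on the source. By (\ref{top}) we have $Q\cong N$ and $E'\subset E$. The sheaf $E$ is Gieseker semistable, and its reduced Hilbert polynomial is smaller than that of $\eE_W$ by (\ref{ch3}). So $E'$ does not destabilize.

\medskip
\textit{Step 4. Counting.}
The unique Jordan-H\"older factor of $\eE_W$ of class $3n\gamma$ is $E_{\rho_W\otimes\lambda_1^{\deg}}$. It determines $W$, by Proposition~\ref{ext} and Lemma~\ref{matrix} (ii). By Lemma~\ref{count}, we have constructed at least $2^{n^2}$ non-isomorphic sheaves. Since $n=\lfloor r/(w+3)\rfloor$, this proves the theorem.
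\end{proof}

Since $\lvert Z_a(r\gamma+\gamma')\rvert=O(r)$, Corollary~\ref{cor1} follows from Theorem~\ref{main} and Proposition~\ref{upper}. Corollary~\ref{cor2} follows from the last assertion of Theorem~\ref{main}.

\subsection{Problem of incorporating signs}
Each sheaf $\eE_W$ contributes $+1$ to the numerical DT invariant, and also to the Euler characteristic invariant of the kind used in~\cite{Tod}. We have no control over the other components of the moduli space, and their contributions could be negative. Physics predicts that the cancellation does not change the order of growth. Our method does not decide this.

\begin{problem}\label{prob}
Does every Calabi-Yau 3-fold have a stability condition $\sigma$ and a constant $c>0$ such that
$$\max_{\lvert Z(v)\rvert\le R}\lvert\mathrm{DT}_\sigma(v)\rvert\ge e^{cR^2}$$
for arbitrarily large $R$?
\end{problem}

\begin{thebibliography}{99}
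\bibitem{AKP} S.~Alexandrov, A.~Klemm and B.~Pioline, Large order enumerative geometry, black holes and black rings, arXiv:2605.19552.
\bibitem{BaMS} H.~Bass, J.~Milnor and J.-P.~Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\mathrm{Sp}_{2n}$ $(n\ge2)$, Publ. Math. IH\'ES 33 (1967).
\bibitem{BMS} A.~Bayer, E.~Macr\`i and P.~Stellari, The space of stability conditions on abelian threefolds, and on some Calabi-Yau threefolds, Invent. Math. 206 (2016).
\bibitem{BMT} A.~Bayer, E.~Macr\`i and Y.~Toda, Bridgeland stability conditions on threefolds I: Bogomolov-Gieseker type inequalities, J. Algebraic Geom. 23 (2014).
\bibitem{Bea} A.~Beauville, Prym varieties and the Schottky problem, Invent. Math. 41 (1977).
\bibitem{BBB} I.~Bena, M.~Berkooz, J.~de Boer, S.~El-Showk and D.~Van den Bleeken, Scaling BPS solutions and pure-Higgs states, JHEP 11 (2012).
\bibitem{BBDJS} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce and B.~Szendr\H{o}i, Symmetries and stabilization for sheaves of vanishing cycles, J. Singul. 11 (2015).
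\bibitem{BriS} T.~Bridgeland, Stability conditions on triangulated categories, Ann. of Math. 166 (2007).
\bibitem{BriK} T.~Bridgeland, Stability conditions on K3 surfaces, Duke Math. J. 141 (2008).
\bibitem{BriH} T.~Bridgeland, Hall algebras and curve-counting invariants, J. Amer. Math. Soc. 24 (2011).
\bibitem{CF} Y.~Cheng and S.~Feyzbakhsh, Stability conditions on threefolds, arXiv:2607.04788.
\bibitem{DM} F.~Denef and G.~Moore, Split states, entropy enigmas, holes and halos, arXiv:hep-th/0702146.
\bibitem{HKMT} M.~Huang, A.~Klemm, M.~Mari\~no and A.~Tavanfar, Black holes and large order quantum geometry, arXiv:0704.2440.
\bibitem{KK} M.~Kapovich and J.~Koll\'ar, Fundamental groups of links of isolated singularities, J. Amer. Math. Soc. 27 (2014).
\bibitem{KS} M.~Kontsevich and Y.~Soibelman, Analyticity and resurgence in wall-crossing formulas, Lett. Math. Phys. 112 (2022).
\bibitem{Li} C.~Li, A remark on stability conditions on smooth projective varieties, arXiv:2601.22994.
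\bibitem{LLL} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, Stability conditions and moduli spaces on projective families, arXiv:2607.28411.
\bibitem{Mac} A.~Maciocia, Computing the walls associated to Bridgeland stability conditions on projective surfaces, Asian J. Math. 18 (2014).
\bibitem{MP} A.~Maciocia and D.~Piyaratne, Fourier-Mukai transforms and Bridgeland stability conditions on abelian threefolds, Algebr. Geom. 2 (2015).
\bibitem{MSW} J.~Maldacena, A.~Strominger and E.~Witten, Black hole entropy in M-theory, JHEP 12 (1997).
\bibitem{MTV} E.~Mukhin, V.~Tarasov and A.~Varchenko, Schubert calculus and representations of the general linear group, J. Amer. Math. Soc. 22 (2009).
\bibitem{Par} J.~Pardon, Universally counting curves in Calabi-Yau threefolds, arXiv:2308.02948.
\bibitem{SV} A.~Strominger and C.~Vafa, Microscopic origin of the Bekenstein-Hawking entropy, Phys. Lett. B 379 (1996).
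\bibitem{Tod} Y.~Toda, Generating functions of stable pair invariants via wall-crossings in derived categories, Adv. Stud. Pure Math. 59 (2010).
\bibitem{Vak} R.~Vakil, Murphy's law in algebraic geometry: badly-behaved deformation spaces, Invent. Math. 164 (2006).
\bibitem{Voi} C.~Voisin, On integral Hodge classes on uniruled or Calabi-Yau threefolds, arXiv:math/0412279.
\end{thebibliography}

\end{document}
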